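\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\Ps}{\mathbf{P}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\HdR}{H^1_{\mathrm{dR}}}

\DeclareMathOperator{\aut}{Aut}
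\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\numberwithin{equation}{section}

\title[Ranks in towers of rational function fields]{Mordell-Weil ranks in towers of rational function fields over $\mathbf{C}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14J27, 11G05, 14K15}

\begin{document}

\begin{abstract}
Let $E$ be a non-isotrivial elliptic curve over $\C(t)$. We show that the rank of $E$ is bounded in every tower of rational function fields, unless both $E$ and the tower are defined over $\Qb$. This answers a question of Ulmer for all but countably many non-isotrivial elliptic surfaces.

The proof rests on a finiteness theorem for simple abelian varieties over $\C(t)$. The algebraic points of bounded ramification generate a finitely generated group, unless for every derivation of $\C$ the points of bad reduction satisfy a common first order differential equation of bounded degree.
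\end{abstract}

\maketitle

\section{Introduction}\label{secIntro}
Let $E$ be a non-isotrivial elliptic curve over $K=\C(t)$ and let $f:C'\to \Ps^1$ be a finite cover. Hodge theory bounds the rank of $E(\C(C'))$ by a constant times $\deg f$. Suppose for instance that $f$ is Galois with group $G$ and has $s$ branch points, all of them points of good reduction. Then the bound of P\'al \cite{PalMW}, for which Kloosterman \cite{Klo} gave a geometric proof, reads
\begin{equation}\label{eqnPal} \rank E(\C(C'))\leq \#G\cdot (c_E-d_E/6+s-2),\end{equation}
where $c_E$ and $d_E$ are the degrees of the conductor and of the minimal discriminant.

One would like to know whether the rank grows at all when $C'$ runs through a tower. Of particular interest are \emph{rational towers}, by which we mean chains of finite extensions $K=K_0\subset K_1\subset \cdots$ with $K_n=\C(t_n)$ for all $n$. Each level of such a tower gives again an elliptic curve over $\C(t)$, and it is not known whether the ranks of elliptic curves over $\C(t)$ are bounded. In characteristic $p$, rational towers do produce arbitrarily large ranks \cite{UlmAnn}. Over $\C$, Ulmer's conjecture on rational curves predicts that the rank of $E$ is bounded in every rational tower \cite[Section 6]{UlmRat}.

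We say that a rational tower is \emph{defined over $\Qb$} if the generators can be chosen such that $t_n\in \Qb(t_{n+1})$ for all $n$. Our main result is the following.

\begin{theorem}\label{mainThm}
Let $K_0\subset K_1\subset\cdots$ be a rational tower and let $E/K_0$ be a non-isotrivial elliptic curve. Suppose that $\rank E(K_n)$ is unbounded. Then one can write $K_n=\C(t_n)$ in such a way that $t_n\in\Qb(t_{n+1})$ for all $n$ and that $E$ is defined over $\Qb(t_0)$.
\end{theorem}

Thus Ulmer's prediction holds for $E$ as soon as four of its points of bad reduction have a transcendental cross-ratio. This leaves out only countably many elliptic surfaces. Nothing is assumed about the degrees, the branch points or the monodromy groups in the tower. Theorem~\ref{thmAbTower} is a version for abelian varieties. We do not settle the case in which both $E$ and the tower are defined over $\Qb$: our method uses derivations of $\C$ and gives no information there.

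Theorem~\ref{mainThm} will be deduced from a result on all covers of small ramification at once. Let $A$ be an abelian variety over $K$ and let $P\in A(\Kb)$. Let $f:C'\to\Ps^1$ be the cover with function field $K(P)$, and let $e_y$ denote its ramification indices. Set
\[ \rho(P)=\frac{1}{\deg f}\sum_{y\in C',\; e_y>1} e_y.\]
If $f$ has $s$ branch points then $\rho(P)\leq s$. If $C'$ has genus at most one then $\rho(P)\leq 4$, by the Riemann-Hurwitz formula and the inequality $e_y\leq 2(e_y-1)$. For a real number $\rho\geq 1$ let $A_\rho\subset A(\Kb)$ be the subgroup generated by all $P$ with $\rho(P)\leq\rho$.

\begin{theorem}\label{thmChar}
For each $g\geq 1$ there is a constant $c(g)$ with the following property. Let $A$ be a $K$-simple abelian variety of dimension $g$, let $S\subset\Ps^1(\C)$ be its set of points of bad reduction, and let $\rho\geq 1$. Suppose that $A_\rho$ is not finitely generated. Then for every derivation $\partial$ of the field $\C$ there is a nonzero polynomial $\Phi\in\C[t,v]$ of degree at most $c(g)\rho$ such that
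\[ \Phi(b,\partial b)=0\quad\mbox{for all } b\in S\setminus\{\infty\}.\]
One may take $c(1)=2304$.
\end{theorem}

The point is that the degree of $\Phi$ is bounded independently of $\#S$. This makes it easy to violate the condition, even with a single transcendental number.

\begin{corollary}\label{corGrid}
Let $\theta\in\C$ be transcendental and let $M>2304\rho$ be an integer. Let $E/K$ be any elliptic curve which has bad reduction at all the points $i+j\theta$ with $i,j\in\{1,\dots,M\}$. Then $E_\rho$ is finitely generated.
\end{corollary}

For such a curve, and for covers with at most $\rho$ branch points, the right hand side of (\ref{eqnPal}) can be replaced by a constant which depends neither on $G$ nor on the position of the branch points. If $\rho\geq 4$, then the rational and elliptic multisections of the associated surface have bounded degree over the base. For rational curves this is Ulmer's conjecture for that surface.

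The proof of Theorem~\ref{thmChar} has the following ingredients. Let $\eta$ be a regular one-form on $A$, and consider the differential operators in $d/dt$ and $\partial$ which annihilate the periods of $\eta$ and all integrals $\int_0^P\eta$ with $P\in A_\rho$.
\begin{enumerate}
\item A derivative of order $k$ of $\int_0^P\eta$ has poles of order $O(k)$, and these lie over $S$ or at ramification points. This bounds the degree of the vector bundle spanned by the derivatives of order at most $k$ from above.
\item For a suitable $\eta$ the slope of this bundle is at least a constant times $\#S$. Since there are about $k^2/2$ derivatives, we find a nonzero annihilating operator of bounded order.
\item The symbols of the annihilating operators cut out a curve and finitely many points on a ruled surface. For $k\to\infty$ the estimate in (1) bounds the degree of this curve.
\item If $A_\rho$ is not finitely generated, then the isolated points can be removed without affecting the periods. This uses a theorem of Andr\'e and the equidimensionality of characteristic varieties.
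\item The periods are singular along $t=b$ for each $b\in S$. Hence the curve passes through $(b,\partial b)$.
\end{enumerate}
We then apply Theorem~\ref{thmChar} at every level of a tower. The resulting curves turn out to be pullbacks of each other. If they have one sheet over $\Ps^1$, then the tower descends to $\Qb$. If they have several sheets, then the tower becomes abelian after a finite base change, and a theorem of Dolce and Tropeano \cite{DT} applies.

Bounded ranks in the Kummer tower $\C(t^{1/n})$ were found for special curves by Shioda \cite{Shi}, Stiller \cite{Sti}, Fastenberg \cite{Fab} and Berger \cite{Ber}. Silverman \cite{SilvTower} and Ellenberg \cite{EllMW} studied towers with a fixed branch locus. Dolce and Tropeano \cite{DT} recently proved boundedness in all abelian towers with a fixed branch locus, and deduced it for those rational towers whose Galois closures over $K$ have bounded genus. For arbitrary rational towers the closest earlier result is due to Ulmer \cite{UlmRat}: a very general $E$ of height at least three has no nonzero point over any rational extension of $K$. The introduction of \cite{UlmRat} also describes a construction by Bogomolov and Tschinkel of surfaces without multisections of low genus. Ulmer's proof, which adapts an idea of Voisin, differentiates in all directions of the moduli space, whereas we need only one direction. Differentiating abelian integrals to study Mordell-Weil groups is an idea of Manin \cite{Man}, and the points $(b,\partial b)$ are points of a first jet space as used by Buium \cite{Bui}.

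Section~\ref{secNeron} contains the facts on bad reduction that we need. In Section~\ref{secManin} we construct a $D$-module from the points of $A_\rho$ and prove the estimate in (1). Theorem~\ref{thmChar} and Corollary~\ref{corGrid} are proved in Section~\ref{secChar}, and Theorem~\ref{mainThm} in Section~\ref{secTower}.

\section{Inertia groups and N\'eron models}\label{secNeron}
In Sections~\ref{secNeron}--\ref{secChar} let $A$ be a $K$-simple abelian variety of dimension $g$ over $K=\C(t)$, with set of bad points $S$.

\begin{notation}
Let $G_K=\Gal(\Kb/K)$ and let $\V$ be the local system $H_1(A,\Q)$ on $\Ps^1\setminus S$. The largest constant abelian subvariety of $A_{\Kb}$ is $G_K$-stable, so it is zero or all of $A_{\Kb}$. In the first case set $T=0$. In the second case write $A_{\Kb}=A_0\times_{\C}\Kb$ and set $T=A_0(\C)\subset A(\Kb)$. Note that $G_K$ acts on $T$ through automorphisms of $A_0$.
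\end{notation}

\begin{lemma}\label{lemInertia}
Let $b\in S$. No nonzero sub-local system of $\V\otimes\C$, or of its dual, has trivial monodromy around $b$. Moreover, there are topological generators $\gamma_1,\dots,\gamma_{2g}$ of inertia groups above $b$ such that the group $\Gamma_b\subset A(\Kb)$ of their common fixed points has finite torsion and has finite intersection with $T$.
\end{lemma}
\begin{proof}
Let $\V'\subset\V$ be the largest sub-local system with trivial monodromy around $b$. Its formation commutes with extension of scalars. The local system $\V$ is semisimple and $\V'$ is stable under $\End(\V)$, so $\V'$ is the image of a central idempotent. The centre of $\End(\V)$ is of type $(0,0)$, hence $\V'$ comes from an abelian subvariety of $A$ \cite[4.2.6, 4.2.8, 4.4.3]{DelHodge}. This subvariety has good reduction at $b$ by the criterion of N\'eron-Ogg-Shafarevich. Since $A$ is simple we get $\V'=0$. A polarization identifies $\V$ with its dual, which proves the first claim.

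The conjugates of a loop around $b$ therefore have no common nonzero fixed vector in a stalk of $\V$. For dimension reasons the same is true for $2g$ of them. These fix only finitely many elements of $H_1(A,\Q/\Z)$, so $\Gamma_b$ has finite torsion. Finally, $\Gamma_b\cap T$ is a closed subgroup of an abelian variety and has finite torsion, so it is finite.
\end{proof}

\begin{lemma}\label{lemFinGen}
Suppose that $\rho\leq \#S/(4g)$ and that $A_\rho/(A_\rho\cap T)$ has finite rank. Then $A_\rho$ is finitely generated.
\end{lemma}
\begin{proof}
There is a finite Galois extension $L/K$ such that $T\subset A(L)$ and such that every point of $A_\rho$ has a positive multiple in $A(L)$. Let $P$ satisfy $\rho(P)\leq \rho$, and let $O$ be its $G_K$-orbit. Then $O$ is contained in at most $[L:K]$ cosets of the torsion subgroup.

The number $\rho(P)$ is the sum over $x\in\Ps^1(\C)$ of the proportion of $O$ that is moved by a generator of an inertia group above $x$. Hence this proportion is at most $1/(4g)$ for some $b\in S$, and then at least half of $O$ lies in $\Gamma_b$. Therefore
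\[ \#O\leq 2[L:K]\max_{b\in S}\#(\Gamma_b)_{\mathrm{tors}}.\]
So $L(P)/L$ has bounded degree. It is also unramified outside the places above $S$. There are finitely many such extensions, so all these points $P$ are defined over one finite Galois extension $L'/K$ containing $L$.

The group $A(L')/T$ is finitely generated by the Lang-N\'eron theorem. By Lemma~\ref{lemInertia} so is $\Gamma_b\cap A(L')$. Now $A_\rho$ is contained in the sum of the finitely many groups $\sigma(\Gamma_b\cap A(L'))$ with $b\in S$ and $\sigma\in\Gal(L'/K)$.
\end{proof}

Let $\cA\to\Ps^1$ be the N\'eron model of $A$ and let $\omega=\Lie(\cA)^\vee$. For a finite cover $f:C'\to\Ps^1$ let $\cA'$ and $\omega'$ be the corresponding objects on $C'$. Let $y\in C'$ have ramification index $e$ and local parameter $w$. After completion, $\Lie(\cA)$ is the module of invariants of the inertia group $\mu_e$ in $\Lie(\cA')$ \cite{Edi}. Decomposing $\Lie(\cA')$ under $\mu_e$ we obtain
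\begin{equation}\label{eqnNeron} w^{e-1}(f^*\omega)_y\subset \omega'_y\subset (f^*\omega)_y.\end{equation}

\begin{lemma}\label{lemLine}
There is a positive integer $\kappa$, depending only on $g$, such that $\omega$ has a line subbundle $\cL$ with $\deg\cL\geq \#S/\kappa$. For $g=1$ one may take $\kappa=12$.
\end{lemma}
\begin{proof}
For $g=1$ the minimal discriminant is a nonzero section of $\omega^{12}$ vanishing on $S$.

In general $A_1=(A\times A^\vee)^4$ has a principal polarization, by Zarhin's trick. In characteristic zero an isogeny induces an isomorphism on the Lie algebras of the N\'eron models, so the bundle $\omega_1$ attached to $A_1$ is $\omega^{\oplus 8}$. The Hodge line bundle is ample on the Satake compactification. Hence there is an integer $k>0$, depending only on $g$, such that the Siegel cusp forms of degree $8g$ and weight $k$ have no common zero. Evaluating a suitable one at $A_1$ gives a nonzero rational section $F$ of $(\det\omega_1)^k$.

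Take a cover $f$ over which $A$ is semistable. Then $f^*F$ is a regular section of $(\det\omega_1')^k$ which vanishes at the points of bad reduction \cite[Chapter V]{FC}. By (\ref{eqnNeron}) the section $F$ is regular, and it vanishes at every $b\in S$ where the reduction is not potentially good. If the reduction at $b\in S$ is potentially good, then the second inclusion in (\ref{eqnNeron}) is strict above $b$. Indeed, otherwise $f^*\cA\to\cA'$ would be \'etale there, and $A$ would have good reduction at $b$. So $F$ vanishes on all of $S$, and $\#S\leq 8k\deg\omega$. Since $\omega$ is a direct sum of $g$ line bundles we may take $\kappa=8kg$.
\end{proof}

\section{The $D$-module attached to the points of bounded ramification}\label{secManin}
Fix a transcendence basis of $\C/\Q$. In this section $\partial$ is a nonzero derivation of $\C$ which kills all but finitely many elements of this basis. Then every finite subset of $\C$ lies in a finitely generated subfield which is stable under $\partial$.

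\begin{notation}
Extend $\partial$ to $K$ by $\partial t=0$ and let $\delta=d/dt$. These two derivations commute. Let $D=K[\delta,\partial]$ be the ring of differential operators they generate. Let
\[ \cT=T_{\Ps^1}\oplus\cO\partial\cong\cO(2)\oplus\cO\]
be the sheaf of those elements of $K\delta\oplus K\partial$ that preserve $\cO=\cO_{\Ps^1}$. For $x\in\C$ set $z=t-x$ and $\xi_x=\partial+(\partial x)\delta$. For $x=\infty$ set $z=1/t$ and $\xi_x=\partial$. In both cases set $\delta_x=d/dz$. Then $\delta_x$ and $\xi_x$ commute, they form a basis of $\cT_x$, and $\xi_x z=0$.
\end{notation}

Let $Z$ be a finite $G_K$-stable set of points $P$ with $\rho(P)\leq\rho$, containing $0$. We regard $Z$ as a reduced subscheme of $A$. The relative de Rham cohomology $H_Z=\HdR(A,Z)$ fits into an exact sequence of $K$-vector spaces
\[ 0\to H^0(\cO_Z)/K\to H_Z\to\HdR(A)\to 0.\]
The Gauss-Manin connection makes this a sequence of $D$-modules. We identify an element $u$ of the left hand term with a function on $Z$ vanishing at $0$, so that it has values $u(P)\in K(P)$. With the appropriate sign convention, $u(P)$ is the integral of $u$ along any path from $0$ to $P$. A regular one-form on $A$ has a canonical class in $H_Z$. Let $H$ be the inverse limit of the $H_Z$. Every finite-dimensional subspace of $H$ injects into some $H_Z$.

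\begin{definition}
Let $\cL\subset\omega$ be as in Lemma~\ref{lemLine} and let $\eta$ be a nonzero rational section of $\cL$. Set $M=D\eta\subset H$. For $k\geq 0$ let $\cM_k\subset M$ be the $\cO$-module obtained by applying products of at most $k$ local sections of $\cT$ to $\cL$. It is a vector bundle on $\Ps^1$, and we denote its rank by $r(k)$.
\end{definition}

If $Q\in D$ kills the class of $\eta$ in $\HdR(A)$, then $P\mapsto (Q\eta)(P)$ is a Manin map. So $M$ records the Manin maps of $\eta$ in the two directions $\delta$ and $\partial$, restricted to $A_\rho$.

Let $\cH$ be Deligne's extension of $(\HdR(A),\delta)$ to a vector bundle on $\Ps^1$ with a logarithmic connection whose residues have eigenvalues in $[0,1)$ \cite{DelEq}.

\begin{lemma}\label{lemPoles}
Let $x\in\Ps^1(\C)$ and let $\eta_x$ be a generator of $\cL_x$.
\begin{enumerate}
\item The image of $\xi_x^j\delta_x^i\eta_x$ in $\HdR(A)$ lies in the stalk of $\cH((i+1)S)$ at $x$.
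\item Suppose that $u\in(\cM_k)_x$ maps to zero in $\HdR(A)$. Let $P\in Z$ and let $y$ be a place of $K(P)$ above $x$. Then $u(P)$ is regular at $y$ if $e_y=1$, and has a pole of order at most $(k+1)e_y$ otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
The finitely many objects occurring in each statement and in its proof are defined over a finitely generated $\partial$-stable subfield of $\C$. Spread them out over a smooth $\Q$-variety $B$ with this function field. Then $\partial$ is a vector field on $B$, and the original objects are the fibres over a point $s_0\in B(\C)$ which lies in every nonempty open subscheme of $B$. Near $(x,s_0)$ we use coordinates $(z,s)$ with $s\in B(\C)$. In these coordinates $\delta_x$ differentiates with respect to $z$ and $\xi_x$ with respect to $s$, and the Gauss-Manin connection is differentiation of integrals.

(1) This is clear for $x\notin S$. Let $x\in S$, and choose $e$ such that $A$ becomes semistable after adjoining $w=z^{1/e}$. The periods of a local section of $\omega'$ are $O(|\log z|)$. By (\ref{eqnNeron}) the periods of $\eta_x$ are $O(|z|^{-1})$ in every sector, locally uniformly in $s$. By Cauchy's estimates those of $\xi_x^j\delta_x^i\eta_x$ are $O(|z|^{-i-1})$. The coordinates of this class in a basis of $\cH_x$ are then $O(|z|^{-i-1-\alpha})$ for some $\alpha<1$. So they have poles of order at most $i+1$.

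(2) Let $e=e_y$, let $w=z^{1/e}$ and let $\cA'$ be the N\'eron model over $K(P)$. Some positive multiple $NP$ meets the identity component of the fibre at $y$. The exponential map onto the identity component is a surjective local isomorphism. So near $(y,s_0)$ we have $NP=\exp(\lambda)$ with $\lambda$ a holomorphic section of $\Lie(\cA')$. Hence $\int_0^P\eta_x$ is the sum of a rational multiple of a period of $\eta_x$ and the function $F=\langle\eta_x,\lambda\rangle/N$. By (\ref{eqnNeron}) the function $w^{e-1}F$ is holomorphic in $(w,s)$.

Write $u=Q\eta_x$, with $Q$ of order at most $k$ and regular at $x$. Since $Q$ kills the periods of $\eta_x$ we have $u(P)=QF$. If $e=1$ this is holomorphic. In general $\xi_x$ does not raise the pole order in $w$, and $\delta_x$ raises it by at most $e$.
\end{proof}

\begin{proposition}\label{prpDegree}
For $k\geq 2g$ we have
\[ r(k)\deg\cL\leq\deg\cM_k\leq (k+1)\bigl(\rho\, r(k)+2g\,\#S\bigr).\]
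\end{proposition}
\begin{proof}
Each $\cM_j/\cM_{j-1}$ is a quotient of $\Sym^j\cT\otimes\cL$, and $\Sym^j\cT$ is globally generated. This gives the first inequality.

Let $\cM'$ and $\cM''$ be the kernel and the image of $\cM_k\to\HdR(A)$. The $K$-spans of the images of $\cM_0,\cM_1,\dots$ increase strictly until they become $D$-stable. Since $k\geq 2g$, the span $V$ of $\cM''$ is $D$-stable. The bundle $V\cap\cH$ is Deligne's extension of $V$. Its degree is minus the sum of the traces of the residues, so it is at most zero. Lemma~\ref{lemPoles}(1) now gives $\deg\cM''\leq 2g(k+1)\#S$.

Choose $Z$ such that $\cM_k$ injects into $H_Z$, and a cover $f:C'\to\Ps^1$ over which all points of $Z$ are rational. Let $r'$ be the rank of $\cM'$. There are points $P_1,\dots,P_{r'}\in Z$ such that evaluation at these points is injective on $f^*\cM'$. By Lemma~\ref{lemPoles}(2) this embeds $f^*\cM'$ into a direct sum of $r'$ line bundles, of degrees $(k+1)\rho(P_i)\deg f$. Hence $\deg\cM'\leq(k+1)\rho\, r'$.
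\end{proof}

We also need a form of Manin's theorem of the kernel. It will follow from a theorem of Andr\'e \cite[Theorem 3]{And}, which we recall. Let $B$ be an abelian scheme over a smooth connected complex curve, which acquires no constant part over any finite cover, and let $P$ be a section whose multiples are Zariski dense. Consider the Zariski closure of the monodromy group acting on the periods of $B$ and a logarithm of $P$. Then its unipotent radical is the full group $H_1(B,\Q)$ of translations of the logarithm.

\begin{proposition}\label{prpKernel}
Suppose that $H$ contains a finite-dimensional $\delta$-stable $K$-subspace $V$ whose image in $\HdR(A)$ is nonzero. Then $A_\rho/(A_\rho\cap T)$ has rank at most $2g\dim V$.
\end{proposition}
\begin{proof}
It suffices to prove the bound for the group generated by one set $Z=\{0,P_1,\dots,P_r\}$. Take a smooth connected curve $U$, \'etale over $\Ps^1\setminus S$, over which the points of $Z$ are disjoint sections. The local system $\V_Z=H_1(A,Z;\Q)$ on $U$ is an extension of $\Q^r$ by $\V$. Let $N$ be the unipotent radical of the Zariski closure of its monodromy group. Since $\V$ is semisimple, $N$ is a subspace of $\Hom(\Q^r,\V)$.

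Let $a\in\Z^r$, and suppose that no positive multiple of $P=\sum a_iP_i$ lies in $T$. We claim that $Na=H_1(B,\Q)$ for some nonzero abelian subvariety $B$ of $A_{\Kb}$. For this we may replace $U$ by a finite cover and $a$ by a multiple. If $T=0$, let $B$ be the identity component of the Zariski closure of $\Z P$ and apply Andr\'e's theorem. Otherwise $P$ is a nonconstant map $U\to A_0$ and $Na=P_*H_1(U,\Q)$, so we can take for $B$ the image of the Jacobian of $U$.

Choose $u\in V$ with nonzero image in $\HdR(A)$. Let $W\subset\V_Z\otimes\C$ consist of the cycles over which the integral of $u$ vanishes identically. This is a sub-local system. Its codimension is at most $\dim V$, since all integrals of $u$ satisfy one linear differential equation of at most that order. Let $\Pi=W\cap(\V\otimes\C)$ and let $W'\subset\C^r$ be the image of $W$. Then $NW'\subset\Pi$.

The intersection $\Pi_0$ of all $\sigma\Pi$ with $\sigma\in\aut(\C)$ is defined over $\Q$, and it equals $\sigma_1\Pi\cap\dots\cap\sigma_{2g}\Pi$ for suitable $\sigma_i$. Hence
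\[ W''=\{a\in\C^r : Na\subset\Pi_0\}\]
is defined over $\Q$ and contains $\sigma_1W'\cap\dots\cap\sigma_{2g}W'$. Its codimension is at most $2g\dim V$.

The sum of all abelian subvarieties of $A_{\Kb}$ on which the class of $u$ vanishes is $G_K$-stable and different from $A_{\Kb}$. So it is zero, and $\Pi$ contains no $H_1(B,\Q)$ with $B\neq 0$. By the claim, for every $a\in W''\cap\Z^r$ a positive multiple of $\sum a_iP_i$ lies in $T$.
\end{proof}

\section{The characteristic curve}\label{secChar}
We now prove Theorem~\ref{thmChar} with $c(g)=16g\kappa^2$, where $\kappa$ is as in Lemma~\ref{lemLine}. For $g=1$ this equals $2304$.

If $\#S\leq c(g)\rho$, we take $\Phi=\prod(t-b)$. If $\partial$ kills $S\setminus\{\infty\}$, we take $\Phi=v$. The finite points of $S$ are algebraic over finitely many elements of the transcendence basis, and redefining $\partial$ to be zero on the other elements does not change any $\partial b$. So for the rest of this section we may assume that $\partial$ is as in Section~\ref{secManin}, that
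\begin{equation}\label{eqnLarge} \#S>16g\kappa^2\rho,\end{equation}
and that $A_\rho$ is not finitely generated.

We have
\[ \bigoplus_{j\geq 0}\cM_j/\cM_{j-1}=(\Sym\cT/\cI)\otimes\cL,\]
where $\cI$ is the sheaf of graded ideals generated at $x$ by the symbols of the operators which are regular at $x$ and kill $\eta_x\in M$. Let $\varphi:\Ps(\cT)\to\Ps^1$ be the ruled surface of one-dimensional quotients of $\cT$, and let $X\subset\Ps(\cT)$ be the subscheme defined by $\cI$.

\begin{lemma}\label{lemOperator}
A nonzero operator in $D$ of order less than $8g\kappa$ kills $\eta\in M$. In particular $X\neq\Ps(\cT)$.
\end{lemma}
\begin{proof}
Let $k=8g\kappa-1$. By (\ref{eqnLarge}) and Lemma~\ref{lemLine} we have $(k+1)\rho\leq\frac12\deg\cL$. Proposition~\ref{prpDegree} yields
\[ \tfrac12 r(k)\deg\cL\leq 2g(k+1)\#S\leq 2g\kappa(k+1)\deg\cL.\]
Hence $r(k)\leq (k+1)^2/2$. The operators of order at most $k$ form a $K$-vector space of dimension $(k+1)(k+2)/2$, which is larger.
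\end{proof}

\begin{definition}
The \emph{characteristic curve} $X_1$ is the divisorial part of $X$. Its components are counted with multiplicity, and fibres of $\varphi$ are included. Let $m$ be the degree of $X_1$ over $\Ps^1$ and let $d$ be the degree of $\cO_{\Ps(\cT)}(1)$ on $X_1$.
\end{definition}

\begin{lemma}\label{lemCurveDeg}
We have $m<8g\kappa$ and $d\leq 2m\rho$.
\end{lemma}
\begin{proof}
On the generic fibre of $\varphi$ the equation of $X_1$ divides the symbol of the operator in Lemma~\ref{lemOperator}. This gives the first inequality.

For large $j$ we have $\cM_j/\cM_{j-1}=\varphi_*\cO_X(j)\otimes\cL$ and $R^1\varphi_*\cO_X(j)=0$. The sheaf $\varphi_*\cO_X(j)$ then has rank $m$, and its Euler characteristic is $\chi(\cO_X(j))=dj+O(1)$. Summing over $j\leq k$ we obtain
\[ r(k)=mk+O(1),\qquad \deg\cM_k=\tfrac12dk^2+O(k).\]
Now let $k$ tend to infinity in the second inequality of Proposition~\ref{prpDegree}.
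\end{proof}

To show that $X_1$ detects the points of $S$ we use the equidimensionality theorem of Kashiwara and Gabber, in the following form \cite[Appendix IV, Theorems 4.11 and 4.15]{Bjo}. Let $R$ be a positively filtered ring such that $\Gr R$ is a commutative regular noetherian ring of finite dimension. For a finitely generated $R$-module $N$ let $\Ch(N)\subset\Spec\Gr R$ be the support of the graded module of a good filtration. Suppose that $\Ch(N')$ has the same codimension $q$ for all nonzero submodules $N'\subset N$. Then every irreducible component of $\Ch(N)$ has codimension $q$.

For $b\in S$ let $p_b\in\varphi^{-1}(b)$ be the point at which the symbol of $\xi_b$ vanishes.

\begin{proposition}\label{prpThrough}
For every $b\in S$ the point $p_b$ lies on $X_1$.
\end{proposition}
\begin{proof}
The $D$-module $M$ is noetherian, so it has a largest submodule $M_0$ which is finite-dimensional over $K$. By (\ref{eqnLarge}) and Lemma~\ref{lemFinGen} the group $A_\rho/(A_\rho\cap T)$ has infinite rank. So $M_0$ maps to zero in $\HdR(A)$ by Proposition~\ref{prpKernel}, and we obtain a map $M/M_0\to\HdR(A)$.

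Let $R=\cO_b[\delta_b,\xi_b]$. Then $\Gr R$ is a polynomial ring in two variables over the discrete valuation ring $\cO_b$. Let $N\subset M/M_0$ be the $R$-module generated by $\eta_b$. The set $\Ch(N)$ is contained in the zero set of $\cI_b$, so it has codimension at least one by Lemma~\ref{lemOperator}. If $N'\subset N$ is a nonzero submodule, then $KN'$ is a nonzero $D$-submodule of $M/M_0$, and is therefore infinite-dimensional. Hence $\Ch(N')$ meets the generic fibre of $\Spec\Gr R\to\Spec\cO_b$ in a curve, and has codimension one. By the equidimensionality theorem all components of $\Ch(N)$ have codimension one. Each of them defines a curve contained in $X$, and hence in $X_1$. So it suffices to show that $\Ch(N)$ contains the line corresponding to $p_b$.

Suppose that it does not. Then $\eta_b\in N$ is killed by an operator $Q\in R$, of order $n$ say, whose symbol does not vanish at $p_b$. After dividing by a unit we have
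\[ Q=\delta_b^n+\sum_{i<n}Q_i\delta_b^i,\qquad Q_i\in\cO_b[\xi_b].\]
This operator also kills the image $\bar\eta\neq0$ of $\eta_b$ in $\HdR(A)$. It follows that
\[ \Lambda=\sum_{i<n}\cO_b[\xi_b]\,\delta_b^i\bar\eta\]
is nonzero and stable under $\delta_b$. By Lemma~\ref{lemPoles}(1) it is contained in $z^{-n}\cH_b$, so it is a finitely generated $\cO_b$-module. Hence $K\Lambda$ is a nonzero subconnection of $\HdR(A)$ which has no singularity at $b$. This contradicts Lemma~\ref{lemInertia}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmChar}]
The curve $X_1$ is the zero divisor of a section of $\cO_{\Ps(\cT)}(m)\otimes\varphi^*\cO(a)$ for some integer $a$. Since $\deg\cT=2$ we have $d=2m+a$. As an element of $H^0(\Sym^m\cT\otimes\cO(a))$ this section can be written as
\[ \sum_{i=0}^m\phi_i(t)\,\delta^i\partial^{m-i},\qquad \phi_i\in\C[t],\quad\deg\phi_i\leq 2i+a.\]
For $b\neq\infty$ the point $p_b$ is given by $t=b$ and $(\delta:\partial)=(1:-\partial b)$. By Proposition~\ref{prpThrough} the nonzero polynomial $\Phi=\sum\phi_i(t)(-v)^{m-i}$ vanishes at all $(b,\partial b)$. Its degree is at most $d$, and $d\leq16g\kappa\rho\leq c(g)\rho$ by Lemma~\ref{lemCurveDeg}.
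\end{proof}

\begin{proof}[Proof of Corollary~\ref{corGrid}]
Choose $\partial$ with $\partial\theta=1$. If $E_\rho$ were not finitely generated, then Theorem~\ref{thmChar} would give a nonzero $\Phi$ of degree less than $M$ such that $\Phi(t+\theta v,v)$ vanishes on $\{1,\dots,M\}^2$. There is no such polynomial.
\end{proof}

\section{Towers of rational function fields}\label{secTower}
Let $K_0\subset K_1\subset\cdots$ be a rational tower such that $N_n=[K_n:K_0]$ tends to infinity. Let $C_n\cong\Ps^1$ be the curve with function field $K_n$.

\begin{definition}
The tower is \emph{virtually abelian} if there is a finite extension $L/K_0$ such that all $LK_n/L$ are abelian and unramified outside one finite set of places.
\end{definition}

\begin{proposition}\label{prpTower}
Let $S_n\subset C_n$ be finite sets with $\#S_0\geq5$. Suppose that for $n'>n$ the set $S_{n'}$ maps into $S_n$, and contains every point above $S_n$ at which $C_{n'}\to C_n$ is unramified. Choose coordinates $t_n$ with $\infty\notin S_n$. Suppose that there is an integer $c$ such that for every $n$ and every derivation $\partial$ of $\C$ some nonzero polynomial of degree at most $c$ vanishes at all $(b,\partial b)$ with $b\in S_n$.

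Then either the tower is virtually abelian, or from some level on it is defined over $\Qb$, in coordinates in which the points of $S_n$ are algebraic.
\end{proposition}

We prove this in three lemmas. Let $k\subset\C$ be a countable algebraically closed field containing all $S_n$ and the coefficients of all maps $C_{n+1}\to C_n$. Let $(s_i)$ be a transcendence basis of $k/\Q$. Choose a derivation $\partial$ of $\C$ such that the numbers $\partial s_i$ are linearly independent over $k$. By the chain rule, the only elements of $k$ killed by $\partial$ are the algebraic numbers.

\begin{lemma}\label{lemCompat}
There are an infinite set $I$ of indices, distinct derivations $\xi_1,\dots,\xi_\nu$ of $\overline{K}_0$ extending $\partial$, with $\nu\geq1$, and polynomials $\Phi_n\in\C[t_n,v]$ for $n\in I$, with the following properties.
\begin{enumerate}
\item $\Phi_n$ has degree $\nu$ in $v$, and its roots are $\xi_1(t_n),\dots,\xi_\nu(t_n)$.
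\item $\Phi_n(b,\partial b)=0$ for all $b\in S_n$.
\item The degree $h_n$ of $\Phi_n$ in $t_n$ satisfies $h_n=o(N_n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $h_n(\nu)$ be the least degree in $t_n$ of a nonzero polynomial which satisfies (2) and has degree at most $\nu$ in $v$. The ramification indices larger than one of $C_n\to C_0$ add up to at most $4N_n$. Hence $h_n(0)=\#S_n\geq N_n$, whereas $h_n(c)\leq c$. Let $\nu\geq1$ be minimal such that $\liminf h_n(\nu)/N_n=0$, and set $h_n=h_n(\nu)$. There are $\epsilon>0$ and an infinite set $I$ such that (3) holds and such that
\begin{equation}\label{eqnEps} h_n(\nu-1)\geq\epsilon N_n,\qquad h_n+2\nu<\frac{\epsilon N_n}{2\nu+2}\qquad(n\in I).\end{equation}
For $n\in I$ let $\Phi_n$ be a squarefree polynomial realizing $h_n(\nu)$. Its degree in $v$ is exactly $\nu$.

Let $n<n'$ be in $I$. Write $x=t_{n'}$ and $t_n=f(x)$, where $f=p/q$ has degree $N_{n'}/N_n$. Let $f^\partial$ be the result of applying $\partial$ to $f$, with $\partial x=0$. Then $\partial(f(b))=f^\partial(b)+f'(b)\partial b$. Hence
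\[ \Psi(x,v)=q(x)^{h_n+2\nu}\,\Phi_n\bigl(f(x),f^\partial(x)+f'(x)v\bigr)\]
is a polynomial which vanishes at all $(b,\partial b)$ with $b\in S_{n'}$. It has degree $\nu$ in $v$ and degree at most $(h_n+2\nu)N_{n'}/N_n$ in $x$.

Let $F$ be the greatest common divisor of $\Phi_{n'}$ and $\Psi$. The ideal generated by $\Phi_{n'}/F$ and $\Psi/F$ contains a nonzero $R\in\C[x]$ of degree at most $\nu(h_{n'}+\deg_x\Psi)$. Indeed, take their resultant with respect to $v$, or one of the two if they do not involve $v$. The product $FR$ satisfies (2) at level $n'$. By (\ref{eqnEps}) its degree in $x$ is at most
\[ (\nu+1)(h_{n'}+\deg_x\Psi)<\epsilon N_{n'}\leq h_{n'}(\nu-1).\]
So $F$ has degree $\nu$ in $v$, and $\Phi_{n'}$ and $\Psi$ have the same roots in $\overline{K}_0$.

A derivation $\xi$ of $\overline{K}_0$ extending $\partial$ is determined by $\xi(x)$, which can be prescribed arbitrarily, and it satisfies $\xi(t_n)=f^\partial(x)+f'(x)\xi(x)$. Hence the roots of $\Phi_n$ and those of $\Phi_{n'}$ define the same $\nu$ derivations.
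\end{proof}

In the next two lemmas all levels belong to $I$.

\begin{lemma}\label{lemEuclid}
If $\nu\geq2$ then the tower is virtually abelian.
\end{lemma}
\begin{proof}
Let $l=\nu(\nu-1)$. The differences $\xi_i-\xi_j$ are $\C$-linear derivations, so
\[ \psi=\frac{(dt_n)^l}{\prod_{i\neq j}\bigl(\xi_i(t_n)-\xi_j(t_n)\bigr)}\]
does not depend on $n$. Up to sign, the denominator is the discriminant of $\Phi_n$ divided by the $(2\nu-2)$-th power of its leading coefficient. So $\psi$ is a nonzero rational $l$-differential on each $C_n$, with $o(N_n)$ zeros and poles counted with multiplicity.

For $y\in C_n$ set $a(y)=1+\ord_y(\psi)/l$. If $y'\in C_{n'}$ lies above $y$ with ramification index $e$, then $a(y')=e\,a(y)$. Moreover
\[ \sum_{y\in C_n}|1-a(y)|=o(N_n),\qquad \sum_{y\in C_n}(1-a(y))=2.\]
If $a(y)>1$ or $a(y)<0$, then the points above $y$ contribute at least a positive constant times $N_{n'}$ to the first sum at level $n'$. Hence $0\leq a(y)\leq1$ at all levels. Then the second sum shows that at each level at most $2l$ points have $a(y)<1$.

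If $a(y)>0$, then the ramification indices above $y$ are at most $1/a(y)$. So the number of points above $y$ tends to infinity, and one of them has $a(y')=1$. Therefore $a(y)=1/m_y$ with $m_y$ a positive integer. Applying this to every $y'$ above $y$, we see that all ramification indices above $y$ divide $m_y$. Set $m_y=\infty$ if $a(y)=0$.

Fix $n\in I$. The Galois group of the Galois closure of $\bigcup K_{n'}$ over $K_n$ is thus a quotient of the profinite completion of the fundamental group of the orbifold $(C_n,(m_y))$. We have $\sum(1-1/m_y)=2$, so the signature of this orbifold is one of
\[ (\infty,\infty),\ (2,2,\infty),\ (2,2,2,2),\ (3,3,3),\ (2,4,4),\ (2,3,6).\]
These are quotients of $\C^*$ or of an elliptic curve by a finite group. Their fundamental groups have an abelian subgroup of finite index.
\end{proof}

\begin{lemma}\label{lemDescent}
If $\nu=1$ then the curves $C_n$ with $n\in I$ have coordinates in which the maps between them and the points of $S_n$ are defined over $\Qb$.
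\end{lemma}
\begin{proof}
Write $\Phi_n=p_1v+p_0$ and $\xi=\xi_1$. Then $\xi(t_n)=-p_0/p_1$, so $\xi$ preserves each $K_n$. For $y\in C_n$ let $z$, $\delta_y$ and $\xi_y$ be as in Section~\ref{secManin}, and let $a(y)\geq0$ be the pole order of $\xi(z)/z$ at $y$. For $y\neq\infty$ we have $a(y)=0$ if and only if $\xi(t_n)$ takes the value $\partial y$ at $y$.

Let $y'\in C_{n'}$ lie above $y$, with ramification index $e$ and with $w$ as its chosen local parameter. Write $z=uw^e$ with $u$ a unit. From $\xi=\xi_{y'}+\xi(w)\delta_{y'}$ we get
\[ \frac{\xi(z)}{z}=\frac{\xi(w)}{w}\Bigl(e+w\frac{\delta_{y'}u}{u}\Bigr)+\frac{\xi_{y'}u}{u}.\]
Hence $a(y')=e\,a(y)$. The case $e=1$ of this computation shows that $a(y)$ does not depend on the coordinate.

The sum of $a(y)-1$ over the points of $C_n$ with $a(y)\geq2$ is at most the degree of $\xi(t_n)$, hence at most $h_n$. A point with $a(y)\geq2$ would give $h_{n'}\geq N_{n'}/N_n$ for all $n'>n$, contradicting Lemma~\ref{lemCompat}(3). So $a(y)\leq1$ at all levels.

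Suppose that $a(y)=1$ for some $y\in S_n$. Then $C_{n'}\to C_n$ is unramified above $y$. So there are $N_{n'}/N_n$ points $b\in S_{n'}$ with $a(b)=1$. Since $\Phi_{n'}(b,\partial b)=0$, each of them is a zero of the leading coefficient of $\Phi_{n'}$. Again we find $h_{n'}\geq N_{n'}/N_n$, a contradiction. Hence $a(y)=0$ for all $y\in S_n$.

By (\ref{eqnEps}) we have $\#S_n=h_n(0)\geq h_n(\nu-1)\geq\epsilon N_n>3$. Change $t_n$ by a M\"obius transformation over $k$ such that $0,1,\infty\in S_n$. Then $\xi(t_n)$ is a polynomial of degree at most one which vanishes at $0$ and $1$. So $\xi(t_n)=0$. It follows that $\partial b=0$ for all finite $b\in S_n$. If $t_n=f(t_{n'})$, it also follows that $f^\partial=0$. Writing $f$ in lowest terms with monic denominator, we see that $\partial$ kills its coefficients. All these numbers lie in $k$, so they are algebraic.
\end{proof}

We will use the following consequence of Galois theory twice. If $u\in\Qb(x)$ is nonconstant, then the fields between $\Qb(u)$ and $\Qb(x)$ correspond bijectively, by extension of constants, to the fields between $\C(u)$ and $\C(x)$.

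\begin{proof}[Proof of Proposition~\ref{prpTower}]
Combine the three lemmas. If $\nu=1$, then a level lying between two levels in $I$ is defined over $\Qb$ by the remark above. Its set $S_n$ maps into a set of algebraic points, so it consists of algebraic points.
\end{proof}

For virtually abelian towers we use the following case of the theorem of Dolce and Tropeano \cite[Theorem A(i)]{DT}. Let $L$ be the function field of a complex curve, let $A$ be an abelian variety over $L$ and let $\Sigma$ be a finite set of places. Then the rank of $A(L')$ modulo the $L'/\C$-trace is bounded as $L'$ runs through the finite abelian extensions of $L$ unramified outside $\Sigma$. This is the only place where their work enters.

\begin{theorem}\label{thmAbTower}
Let $K_0\subset K_1\subset\cdots$ be a rational tower. Let $A/K_0$ be an abelian variety which is simple and non-constant over every $K_n$. If $\rank A(K_n)$ is unbounded, then from some level on the tower is defined over $\Qb$, in coordinates in which the points of bad reduction of $A$ are algebraic.
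\end{theorem}
\begin{proof}
Each $A(K_n)$ is finitely generated by the Lang-N\'eron theorem, so $N_n\to\infty$. Let $S_n\subset C_n$ be the set of points of bad reduction over $K_n$. The Grothendieck-Ogg-Shafarevich bound gives $\rank A(K_n)\leq 2g\,\#S_n$, where $g=\dim A$. After dropping the first levels we may therefore assume that $\#S_0\geq5$. Good reduction persists under every base change, and bad reduction persists at unramified points.

By L\"uroth's theorem every point of $\bigcup A(K_{n'})$ generates a rational function field over $K_n$. So for each $n$ the group $(A_{K_n})_4$ has infinite rank. By Theorem~\ref{thmChar} the hypotheses of Proposition~\ref{prpTower} hold with $c=4c(g)$.

It remains to exclude that the tower is virtually abelian. The group $A(K_n)\cap T$ is a closed subgroup of an abelian variety and is finitely generated, so it is finite. Hence $\rank A(K_n)$ is at most the rank of $A(LK_n)$ modulo the trace, for any finite extension $L/K_0$. In a virtually abelian tower this would be bounded, by the theorem of Dolce and Tropeano.
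\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainThm}]
We first note that a non-isotrivial elliptic curve over $\C(t)$ whose points of bad reduction are algebraic is defined over $\Qb(t)$. Indeed, by Shafarevich's finiteness theorem it has only finitely many conjugates under $\aut(\C/\Qb)$. So its $j$-invariant lies in $\Qb(t)$, and it is a quadratic twist of a curve over $\Qb(t)$ by a monic squarefree polynomial. Each root of this polynomial is a point of bad reduction of one of the two curves, and so it is algebraic.

By Theorem~\ref{thmAbTower} and this remark there is a level $n$ from which on the tower is defined over $\Qb$, and such that $j(E)\in\Qb(t_n)$. The fields $K_0,\dots,K_{n-1}$ lie between $\C(j(E))$ and $\C(t_n)$. Hence they have generators with $t_i\in\Qb(t_{i+1})$. A point of bad reduction of $E$ on $C_0$ is a branch point of $C_n\to C_0$, or is the image of a point of bad reduction on $C_n$. In both cases it is algebraic. So $E$ is defined over $\Qb(t_0)$.
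\end{proof}

\end{document}
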